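\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\tp}[1]{{}^t#1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Archimedean Jacquet--Mao transfer]{The Archimedean smooth transfer for the Jacquet--Mao comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jacquet and Mao proposed to study orthogonal periods on $\GL_n$ by comparing Kloosterman integrals on symmetric matrices with those on the metaplectic double cover of $\GL_n$. We prove the smooth transfer for this comparison over $\R$ and $\C$, for every $n$, in both directions and for all Schwartz functions. The real double cover does not extend to the space of matrices, so it carries no evident Fourier transform. We obtain one from the metaplectic Shalika model of the exceptional representation of $\widetilde{\GL}_{2n}$, and show that it commutes with the transfer.
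\end{abstract}

\section{Introduction}\label{section:introduction}
Let $F$ be $\R$ or $\C$, with its normalized absolute value, and let $\psi$ be a nontrivial additive character of $F$. Denote by $X$ the space of invertible symmetric $n\times n$ matrices and by $\tG$ the metaplectic double cover of $G=\GL_n(F)$. Let $T<G$ be the diagonal torus and $N$ the upper triangular unipotent group, with the character $\psi(u)=\psi(\sum u_{i,i+1})$. The Kloosterman integrals of a Schwartz function $\Phi$ on $X$ and of a genuine Schwartz function $f$ on $\tG$ are
\begin{align*}
\Omega(a,\Phi)&=\int_N\Phi(\tp{u}\,a\,u)\psi(u)^2\,du,\\
\Omega(a,f)&=\int_{N\times N}f(\tp{u_1}\,\s(a)\,u_2)\psi(u_1)\psi(u_2)\,du_1\,du_2,\qquad a\in T.
\end{align*}
The section $\s$ is specified in Section~\ref{subsection:groups}. Let $\gamma(t)$ be the Weil index of $x\mapsto\psi(tx^2)$. We say that $\Phi$ and $f$ \emph{match} if for all $a\in T$,
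\[
\Omega(a,\Phi)=\tau(a)\Omega(a,f),\qquad \tau(a)=\prod_{i=1}^n\bigl(|a_i|^{1/2}\gamma(a_i)\bigr)^{n-i}.
\]
Our main result is the existence of matching functions.

\begin{theorem}\label{theorem:main}
Let $n\geq1$. Every Schwartz function on $X$ matches a genuine Schwartz function on $\tG$, and every genuine Schwartz function on $\tG$ matches a Schwartz function on $X$.
\end{theorem}

The problem comes from the conjecture of Jacquet \cite{J91}, that the cuspidal representations of $\GL_n$ with a nonzero period over an orthogonal group are the lifts from the double cover. The integrals above are the regular local terms of the two trace formulas which he and Mao \cite{Mao} proposed to compare. (In some references $f$ is translated on the left by the long Weyl element.)

For $n=2$ the comparison goes back to \cite{J87}, and the Archimedean Bessel identities are due to Baruch and Mao \cite{BM} and to Chai and Qi \cite{CQ}. In higher rank, earlier work concerns non-Archimedean fields. The fundamental lemma for the unit element was proved by Mao \cite{Mao} for $n=3$, and by Do \cite{Do1,Do2} for all $n$, in positive or large residual characteristic. Offen \cite{Of} found an inversion formula for the integrals on $X$. In his account of the subject, Zou (\cite{Zou} Section~1.1) singles out the Archimedean transfer as an open problem. To our knowledge no case with $n\geq3$ was known.

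The closest result is the transfer between Hermitian matrices and the linear group $\GL_n$, proved by Jacquet \cite{J03} over $p$-adic fields and by Aizenbud and Gourevitch \cite{AG13} over $\R$. Both proofs embed the two spaces in vector spaces and show that the transfer commutes with the Fourier transform. We keep this strategy. However, for $F=\R$ and $n\geq2$ the cover does not extend to the space of matrices, and a substitute for the Fourier transform is needed.

The substitute comes from the work of Kaplan \cite{Ka} on the exceptional representations of Kazhdan and Patterson \cite{KP}. Over a $p$-adic field he computed their twisted Jacquet modules by exchanging roots. He deduced that the exceptional representation $\theta$ of $\widetilde{\GL}_{2n}$ has a metaplectic Shalika model, and used products of two Shalika functions in place of Schwartz functions in a Godement--Jacquet integral. Here we take a single Shalika function. A vector $\varphi\in\theta$ defines a genuine function $K_\varphi$ on $\tG$, and every Schwartz function arises in this way. The Weyl element $w$ which interchanges the two blocks of size $n$ plays the role of the Fourier transform.

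On the other side, a Schwartz function $\phi$ on $V^n$, where $V$ is an $n$-dimensional quadratic space, defines a function $K_\phi$ on $X$ by averaging over $\mathrm{O}(V)$. There $w$ is the ordinary Fourier transform. Put $\check K(x)=K(x^{-1})$.

\begin{theorem}\label{theorem:intro inversion}
If $K_\phi$ and $K_\varphi$ match, then so do $\varepsilon\check K_{w\phi}$ and $\check K_{w\varphi}$. Here $\varepsilon(x)$ is an explicit nonzero factor, depending only on $|\det x|$ and on the signature of $x$.
\end{theorem}

See Theorem~\ref{theorem:inversion}. The element $w$ is a product of $n$ commuting reflections. Each of them is described by a twisted Jacquet module of rank $n-1$, which is an exceptional representation of $\widetilde{\GL}_2$. Hence it acts by a Fourier transform in the square root of one variable, exactly as on the symmetric side. This is Theorem~\ref{theorem:Shalika}, an Archimedean form of two cases of \cite{Ka} (Theorem~1.2). The existence of an Archimedean Shalika functional was proved globally by Kaplan and M\"ollers \cite{KM}. We construct it locally, because we need the finer description.

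To deduce Theorem~\ref{theorem:main} we argue by induction on $n$. This leaves the set where all proper leading principal minors vanish. We show that the obstruction to the transfer along this set is finite-dimensional, and remove it using Theorem~\ref{theorem:intro inversion} and a transversality argument in the manner of Shalika \cite{Sh}. Borel summation then completes the proof. We do not compare the singular orbital integrals, and we do not claim that compactly supported functions have compactly supported matches.

Section~\ref{section:preliminaries} fixes the notation and contains the descent to lower rank. The Shalika model is constructed in Section~\ref{section:exceptional}, and the inversion formula is proved in Section~\ref{section:inversion}. Section~\ref{section:transfer} is devoted to Theorem~\ref{theorem:main}.

\section{Preliminaries}\label{section:preliminaries}

\subsection{The groups}\label{subsection:groups}
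Let $F^\circ$ be the identity component of $F^*$. Write $e_i$ and $E_{ij}$ for the standard bases of vectors and matrices, and $N_m$ for the upper triangular unipotent subgroup of $\GL_m$. Over $\C$ the cover splits. In this case we put $\widetilde{\GL}_m=\GL_m$ and $\s(a)=a$, and all functions are regarded as genuine.

Assume $F=\R$. Let $\mathrm{Cl}_m$ be the complex algebra with generators $c_1,\ldots,c_m$ and relations $c_ic_j+c_jc_i=2\delta_{ij}$. The elements $c_v=\sum v_ic_i$, for unit vectors $v\in\R^m$, generate a double cover $\mathrm{Pin}_m$ of $\mathrm{O}_m$, in which $c_v$ lies over the reflection negating $v$. Then $\widetilde{\GL}_m$ is the double cover whose restriction to $\mathrm{O}_m$ is $\mathrm{Pin}_m$. Unipotent subgroups and the group of positive diagonal matrices lift uniquely, and we identify them with their lifts. If $\sgn a_i=(-1)^{\epsilon_i}$ with $\epsilon_i\in\{0,1\}$, put
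\[
\s(a)=\diag(|a_1|,\ldots,|a_m|)\,c_m^{\epsilon_m}\cdots c_1^{\epsilon_1}.
\]
The cocycle of this section is the product of Hilbert symbols $\prod_{i<j}(a_i,b_j)_2$, so this is the cover of \cite{KP}. Given two disjoint diagonal blocks, the identity component of one commutes in the cover with the other.

For $1\leq k\leq n$, let $d_k(t)\in T$ have $t$ in position $k$ and $1$ elsewhere. For $q=(q_j)_{j\neq k}$ put $u_k(q)=1+\sum_{j\ne k}q_jE_{jk}$. An element $g$ of $X$ or $\tG$ is called \emph{$k$-split of type $(y,t)$} if its $k$-th row and column vanish off the diagonal, $g_{kk}=t$, and $y$ is the complementary block.

\subsection{The Weil representation}\label{subsection:Weil}
Let $\mathrm{n}^+(r)$ and $\mathrm{n}^-(r)$ be the upper and lower unipotent elements of $\widetilde{\SL}_2$, and $\mathrm{w}=\mathrm{n}^+(1)\mathrm{n}^-(-1)\mathrm{n}^+(1)$. For a nondegenerate quadratic space $(V,Q)$ put
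\[
\mathcal{F}_Q\xi(v')=\int_V\xi(v)\psi\bigl(Q(v+v')-Q(v)-Q(v')\bigr)\,dv,
\]
with the self-dual measure. The Weil representation $\omega_Q$ on $\Sc(V)$ is determined by
\[
\omega_Q(\mathrm{n}^+(r))\xi=\psi(rQ)\xi,\qquad\omega_Q(\mathrm{w})=\gamma(Q)\mathcal{F}_Q,
\]
where $\gamma(Q)$ is the Weil index \cite{We}. For $s\in F^\circ$, $\diag(s,s^{-1})$ acts by $\xi\mapsto|s|^{\dim V/2}\xi(s\,\cdot)$. The conjugate of $\omega_Q$ by $\diag(t,1)$ is $\omega_{tQ}$. The index is multiplicative in orthogonal sums and equals $1$ on split spaces. Over $\C$ it is trivial. Over $\R$, $\gamma(t)=\gamma(1)^{\sgn t}$ and $\gamma(1)^4=-1$.

Let $\epsilon$ run over $\{\pm1\}$ if $F=\R$ and over $\{1\}$ if $F=\C$. Write $\omega_\epsilon$ for the Weil representation of the form $\epsilon s^2$ on the even functions in $\Sc(F)$. These representations are irreducible and inequivalent. By the Casselman--Wallach theorem (\cite{Wa} Chapter~11),
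\begin{equation}\label{eq:embedding}
(\xi_\epsilon)_\epsilon\mapsto\Bigl(h\mapsto\sum_\epsilon(\omega_\epsilon(h)\xi_\epsilon)(0)\Bigr)
\end{equation}
is a topological isomorphism of $\bigoplus_\epsilon\omega_\epsilon$ onto a closed space $\vartheta$ of smooth functions on $\widetilde{\SL}_2$.

\subsection{Schwartz functions}\label{subsection:Schwartz}
We use the following standard properties of Schwartz spaces on Nash manifolds (see \cite{AG08}, \cite{AG13} Section~2 and \cite{Tr} Chapter~43).
\begin{itemize}
\item Restriction to a closed submanifold is onto, and so is integration along the fibers of a surjective submersion.
\item The Schwartz functions on an open semialgebraic subset are the Schwartz functions which vanish with all derivatives on its complement.
\item Given a finite open semialgebraic covering, every Schwartz function is a sum of Schwartz functions on its members.
\item $\Sc(M\times M')=\Sc(M)\widehat\otimes\Sc(M')$, and $\widehat\otimes$ preserves surjections of Fr\'echet spaces.
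\end{itemize}

The letter $Y$ stands for either $X$ or $\tG$, and functions on $\tG$ are genuine. The group $H$, equal to $N$ or $N\times N$ respectively, acts by $x\mapsto\tp{u_1}xu_2$. It has the character $\chi=\psi(u_1)\psi(u_2)$. In all such formulas $u_1=u_2$ when $Y=X$. The leading principal minors $\Delta_1,\ldots,\Delta_n$ are $H$-invariant. Put
\[
Z=\{x\in Y:\Delta_1(x)=\ldots=\Delta_{n-1}(x)=0\},\qquad Y^d=\{x\in Y:\det x=d\}.
\]
Functions on $X^d$ and $\tG^d$ match if the defining identity holds whenever $\det a=d$. Each $\Omega(a,\cdot)$ is an integral over a closed orbit, hence a continuous functional. Thus the matching pairs form a Fr\'echet space.

\begin{lemma}\label{lemma:descent}
Assume that Theorem~\ref{theorem:main} holds in all ranks less than $n$. Then every function in $\Sc(Y\setminus Z)$ has a match, and so does every function in $\Sc(Y^d\setminus Z)$.
\end{lemma}
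\begin{proof}[Proof of Lemma~\ref{lemma:descent}]
The second assertion follows from the first by restriction. For the first, we may assume that the function is Schwartz on $\{\Delta_i\neq0\}$, for some $i<n$. The elements of this set are $\tp{v_1}\,x''x'\,v_2$, where $x'\in Y_i$ and $x''\in Y_{n-i}$ occupy the two diagonal blocks, and $v_1,v_2$ belong to the unipotent radical of type $(i,n-i)$. (For $Y=X$, $x''x'$ means $\diag(x',x'')$.) Integration over $v_1,v_2$ against $\chi$ maps $\Sc(\{\Delta_i\ne0\})$ onto $\Sc(Y_i)\widehat\otimes\Sc(Y_{n-i})$. Since $\s(a',a'')=\s(a'')\s(a')$, it takes $\Omega(a,\cdot)$ to $\Omega(a',\cdot)\otimes\Omega(a'',\cdot)$. Moreover
\[
\tau(a',a'')=\tau(a')\tau(a'')\bigl(|\det a'|^{1/2}\gamma(a')\bigr)^{n-i}.
\]
The function $|\det x'|^{1/2}\gamma(x')$ is an $N_i$-invariant invertible multiplier of $\Sc(X_i)$. By assumption, the spaces of matching pairs in ranks $i$ and $n-i$ project onto each of their two factors. The same is then true of their completed tensor product.
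\end{proof}

\section{The Shalika model of the exceptional representation}\label{section:exceptional}

\subsection{The exceptional representation}
Put $\mu_i=(m+1-2i)/4$. Let $\mathcal{V}_m$ be the Fr\'echet space of smooth genuine functions on $\widetilde{\GL}_m$ such that
\[
\varphi(uag)=\prod_i|a_i|^{\mu_i}\varphi(g),\qquad u\in N_m,\quad a=\diag(a_i),\quad a_i\in F^\circ.
\]
The action by right translation has moderate growth: for each continuous seminorm $\nu$ there are $r$ and $\nu'$ with $\nu(g\varphi)\leq\|g\|^r\nu'(\varphi)$, where $\|g\|$ bounds the entries of $g^{\pm1}$.

Let $\Theta_m$ be the function with this left equivariance such that $\Theta_m(k)=k\in\mathrm{Cl}_m$ on $\mathrm{Pin}_m$ if $F=\R$, and $\Theta_m=1$ on the unitary group if $F=\C$. Define $\theta_m\subset\mathcal{V}_m$ to be the closed span of the right translates of the coordinates of $\Theta_m$. This is a finite sum of exceptional representations, but we shall only use the definition. The images of the Gaussians under \eqref{eq:embedding} span the coordinates of $\Theta_2|_{\widetilde{\SL}_2}$, so these belong to $\vartheta$.

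We regard $E_{ij}$ as a right derivative, which is taken holomorphic when $F=\C$. In that case every infinitesimal statement has an antiholomorphic counterpart, with the same proof. The next lemma expresses the smallness of $\theta_m$ (cf. \cite{Lu}).

\begin{lemma}\label{lemma:quadratic}
The element $C_{ij}=\sum_kE_{ik}E_{kj}-\frac m2E_{ij}$ acts on $\theta_m$ by $\frac{1-m^2}{16}\delta_{ij}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:quadratic}]
For $\varphi\in\mathcal{V}_m$ and $i<j$ we have $(E_{ij}\varphi)(1)=0$. Therefore
\[
(C_{ii}\varphi)(1)=\Bigl(\mu_i^2+\sum_{k<i}(\mu_i-\mu_k)-\tfrac m2\mu_i\Bigr)\varphi(1)=\tfrac{1-m^2}{16}\varphi(1).
\]
This gives the action of the central element $\sum C_{ii}$. The linear map $C:E_{ij}\mapsto C_{ij}$ is $\mathrm{Ad}$-equivariant, so it remains to show that $C(\mathfrak{sl}_m)$ annihilates $\Theta=\Theta_m$.

Over $\C$, $(C_{ij}\Theta)(1)=0$ for $i\neq j$, by invariance under conjugation by the compact torus. Thus $C(\mathfrak{sl}_m)\Theta$ vanishes at $1$, and then everywhere by the Iwasawa decomposition.

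Over $\R$, let $R_j$ be right multiplication by $c_j$, and put $b=(m-1)/4$ and
\[
\mathsf{D}_i=\sum_kE_{ik}R_k,\qquad\mathsf{D}'_j=\sum_kE_{kj}R_k.
\]
For $i\ne k$ we have $(E_{ik}-E_{ki})\Theta=\frac12\Theta c_ic_k$. Hence $(\mathsf{D}_i\Theta)(1)=(\frac{i-1}2+\mu_i)c_i=bc_i$. The two families $(\mathsf{D}_i\Theta)_i$ and $(R_i\Theta)_i$ transform in the same way under $\mathrm{Pin}_m$, so $\mathsf{D}_i\Theta=bR_i\Theta$. It follows that $\mathsf{D}'_j\Theta=(b-\frac{m-1}2)R_j\Theta=-bR_j\Theta$. For $i\neq j$, the commutation relations give
\[
\mathsf{D}_i\mathsf{D}'_j+\mathsf{D}'_j\mathsf{D}_i=2C_{ij},\qquad \mathsf{D}_iR_j+R_j\mathsf{D}_i=\mathsf{D}'_jR_i+R_i\mathsf{D}'_j=2E_{ij}.
\]
Thus $2C_{ij}\Theta=b^2(R_jR_i+R_iR_j)\Theta=0$. The space of matrices $A$ with $C(A)\Theta=0$ is stable under $\mathrm{O}_m$ and contains the off-diagonal matrices, so it contains $\mathfrak{sl}_m$.
\end{proof}

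\subsection{The Shalika functional}
Take $m=2n$ and label the indices, in increasing order, $1,1',2,2',\ldots,n,n'$. Let $\iota$ and $\iota'$ embed $\tG$ in $\widetilde{\GL}_{2n}$ along the unprimed and primed indices, and put $\mathbf{u}(v)=1+\sum v_{ij}E_{ij'}$. The indices $k,k'$ determine a copy $S_k$ of $\widetilde{\SL}_2$. Let $w_k\in S_k$ correspond to $\mathrm{w}$, and $w=w_1\cdots w_n$.

\begin{theorem}\label{theorem:Shalika}
There is a nonzero continuous functional $\lambda$ on $\theta_{2n}$ with the following properties.
\begin{enumerate}
\item $\lambda(\mathbf{u}(v)\varphi)=\psi(\tr v)\lambda(\varphi)$, and $\lambda(\iota(h)\iota'(h)\varphi)=\lambda(\varphi)$ for $h$ in the identity component of $\tG$.
\item Put $K_\varphi(g)=|\det g|^{(1-2n)/4}\lambda(\iota(g)\varphi)$. If $g\in\tG$ is $k$-split of type $(y,t)$, then
\[
\Xi^g_\varphi(p,q,s)=K_\varphi\bigl(\tp{u_k(p)}\,g\,d_k(s^2)\,u_k(q)\bigr)
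\]
extends to a Schwartz function on $F^{n-1}\times F^{n-1}\times F$, and
\[
\Xi^g_{w_k\varphi}=\gamma(t)\mathcal{F}_Q\Xi^g_\varphi,\qquad Q(p,q,s)=\tp{p}\,y\,q+ts^2.
\]
\item If $t$ and $\det y$ stay in a compact subset of $F^*$, each Schwartz seminorm of $\Xi^g_\varphi$ is $O(\|y\|^{-r})$ for every $r$.
\end{enumerate}
\end{theorem}
\begin{proof}[Proof of Theorem~\ref{theorem:Shalika}]
We use induction on $n$, and let $\lambda'$ be the functional for $n-1$. For $\varphi\in\theta_{2n}$ put $\varphi^\flat(g)=|\det g|^{-1/2}\varphi(g)$, where $g\in\widetilde{\GL}_{2n-2}$. If $n=1$, read $\lambda'(\varphi^\flat)=\varphi(1)$.

For $h\in S_n$ we have $\Theta_{2n}(gh)=|\det g|^{1/2}\Theta_{2n-2}(g)\Theta_2(h)$. Let $\varphi$ be a translate of a coordinate of $\Theta_{2n}$. By the Iwasawa decomposition of the translating element, $(h\varphi)^\flat(g)$ is a finite sum of products $\varphi_1(g)\varphi_2(h)$ with $\varphi_1\in\theta_{2n-2}$ and $\varphi_2\in\vartheta$. By continuity, for all $\varphi\in\theta_{2n}$ we have $\varphi^\flat\in\theta_{2n-2}$, and $h\mapsto\lambda'((h\varphi)^\flat)$ belongs to $\vartheta$. Let $L(\varphi)\in\omega_1$ be its component under \eqref{eq:embedding}.

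The map $L$ is continuous and $S_n$-equivariant. It is invariant under the unipotent radical of type $(2n-2,2)$. It transforms by $\psi(\tr v)$ under $\mathbf{u}(v)$, when $v$ is supported on the indices less than $n$. Also $L\neq0$. Indeed, for a suitable $g\in\widetilde{\GL}_{2n-2}$, the translate $g\Theta_{2n}$ yields the function $\mathsf{c}\,\Theta_2(h)$ with $\mathsf{c}\neq0$. Over $\R$ the element $\mathsf{c}$ lies in $\mathrm{Cl}_{2n-2}$, so both Gaussians occur in this function.

Now we exchange roots, as in \cite{GRS} and in the proof of \cite{Ka} Theorem~3.1. With sums over $j<n$, put
\[
\mathbf{a}(q)=1+\sum q_jE_{jn},\quad \mathbf{a}'(q)=1+\sum q_jE_{jn'},\quad \mathbf{b}(v,p)=1+\sum(v_jE_{nj'}-p_jE_{n'j'}),
\]
and $\Psi_\varphi(v,p)=L(\mathbf{b}(v,p)\varphi)$. The commutators of $\mathbf{b}$ with $\mathbf{a}$ and $\mathbf{a}'$ lie in the image of $\mathbf{u}$, and we obtain
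\begin{equation}\label{eq:Heisenberg}
\Psi_{\mathbf{a}(q)\varphi}(v,p)=\psi(-q\cdot v)\Psi_\varphi(v,p),\qquad \Psi_{\mathbf{a}'(q)\varphi}(v,p)=\psi(q\cdot p)\Psi_\varphi(v,p).
\end{equation}
Thus differentiating $\Psi_\varphi$, or multiplying it by a polynomial in $(v,p)$, amounts to replacing $\varphi$ by a derivative. Together with moderate growth, this shows that $\varphi\mapsto\Psi_\varphi$ is a continuous map into $\Sc(F^{2n-2})\widehat\otimes\Sc(F)$. Define
\[
\Xi_\varphi(p,q,s)=\int\Psi_\varphi(v,p)(s)\psi(-q\cdot v)\,dv,\qquad\lambda(\varphi)=\Xi_\varphi(0,0,1).
\]
Conjugation by $S_n$ acts linearly on $(v,p)$:
\[
\Psi_{\mathrm{n}^+(r)\varphi}(v,p)=\omega_1(\mathrm{n}^+(r))\Psi_\varphi(v+rp,p),\qquad\Psi_{w_n\varphi}(v,p)=\omega_1(\mathrm{w})\Psi_\varphi(p,-v).
\]
Hence $\varphi\mapsto\Xi_\varphi$ intertwines the action of $S_n$ with the Weil representation of $p\cdot q+s^2$. The first identity in (1) follows, by checking it on the four blocks of $v$.

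Let $\kappa\neq0$ be the differential of $\psi$, so that $\lambda\circ E_{ij'}=\kappa\delta_{ij}\lambda$. By Lemma~\ref{lemma:quadratic}, the element
\[
C_{ij'}=\sum_{k=1}^n\bigl(E_{kj'}E_{ik}+E_{ik'}E_{k'j'}\bigr)
\]
acts by zero. Thus $\lambda\circ(E_{ij}+E_{i'j'})=0$, which is the second identity in (1). In particular
\begin{equation}\label{eq:left and right}
K_{\iota'(h_1)\iota(h_2)\varphi}(g)=K_\varphi(h_1^{-1}gh_2),\qquad h_1,h_2\in\widetilde{\SL}_n.
\end{equation}

For $s\in F^\circ$, $\iota(d_n(s^2))$ is the product of $\iota(d_n(s))\iota'(d_n(s))$ and $\diag(s,s^{-1})\in S_n$. Therefore $K_\varphi(d_n(s^2))=\Xi_\varphi(0,0,s)$. Since $\mathbf{a}(q)=\iota(u_n(q))$ and $\mathbf{b}(0,p)=\iota'(\tp{u_n(p)})^{-1}$, \eqref{eq:Heisenberg} and \eqref{eq:left and right} give $\Xi^1_\varphi=\Xi_\varphi$ for $k=n$. This proves (2) when $g=1$ and $k=n$. It also shows $\lambda\neq0$, because $L\neq0$.

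If $g$ is $n$-split of type $(y,t)$, then
\[
\Xi^g_\varphi(p,q,s)=|\det g|^{(1-2n)/4}\,\Xi_{\iota(g)\varphi}(p,t^{-1}yq,s),
\]
and $\iota(g)$ acts on $S_n$ as conjugation by $\diag(t,1)$. So $\varphi\mapsto\Xi^g_\varphi$ intertwines $S_n$ with $\omega_Q$, and $\gamma(Q)=\gamma(t)$. The same formula bounds each seminorm of $\Xi_\varphi^g$ by a power of $\|y\|$ which does not depend on $\varphi$. Multiplication by a polynomial in $y$ amounts to differentiating $\varphi$ along $\mathbf{u}$, so (3) follows. Finally, the case $k<n$ reduces to $k=n$ by \eqref{eq:left and right}, where $h_1=h_2$ lifts a signed permutation matrix of determinant $1$.
\end{proof}

\subsection{The two models}
Put $\Pi_{\tG}=\theta_{2n}$ and $\Pi_X=\bigoplus_V\Sc(V^n)$, where $V$ runs over the isometry classes of nondegenerate quadratic spaces of dimension $n$. If $x\in X$ is the Gram matrix of $(v_1,\ldots,v_n)\in V^n$, put
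\[
K_\phi(x)=\int_{\mathrm{O}(V)}\phi(hv_1,\ldots,hv_n)\,dh,\qquad\phi\in\Pi_X.
\]
On $\Sc(V^n)$, let $w_k$ be the Fourier transform in the $k$-th variable with kernel $\psi(2(v,v'))$, and $w=w_1\cdots w_n$. For symmetric $v$, let $\mathbf{u}(v)$ be multiplication by $\psi(\tr xv)$, where $x$ is the Gram matrix.

\begin{lemma}\label{lemma:symmetric}
Parts (2) and (3) of Theorem~\ref{theorem:Shalika} hold for $\phi\in\Pi_X$ and $g\in X$, with $p=q$ and with the factor $\gamma(t)$ omitted.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:symmetric}]
Let $g$ be the Gram matrix of $(v_j)$. Then $(q,s)\mapsto v=\sum_{j\neq k}q_jv_j+sv_k$ is an isometry from $Q$ onto $V$, and
\[
\Xi^g_\phi(v)=\int_{\mathrm{O}(V)}\phi(hv_1,\ldots,hv_{k-1},hv,hv_{k+1},\ldots,hv_n)\,dh.
\]
The vectors $hv_j$, $j\neq k$, determine $hv_k$ up to sign, and $\|h\|$ is bounded by a polynomial in their norms. So the integral converges in $\Sc(V)$. It commutes with the Fourier transform. Part (3) follows as before, because the $v_j$ can be chosen polynomially bounded in $y$.
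\end{proof}

\begin{lemma}\label{lemma:models}
Let $Y$ be $X$ or $\tG$ and let $\varphi\in\Pi_Y$.
\begin{enumerate}
\item $K_{\mathbf{u}(v)\varphi}(x)=\psi(\tr xv)K_\varphi(x)$. By differentiation, each polynomial $P$ in the entries of $x$ acts on $\Pi_Y$, and $K_{P\varphi}=PK_\varphi$.
\item $K_\varphi$ and its derivatives decrease rapidly when $\det x$ stays in a compact subset of $F^*$. The map $\varphi\mapsto K_\varphi|_{Y^d}\in\Sc(Y^d)$ is continuous.
\item There is a continuous map from a Fr\'echet space to $\Pi_Y$, whose composition with $K$ is a continuous surjection onto $\Sc(Y)$.
\item The operator $wx_{ij}w^{-1}$ acts on the functions $K_\varphi$ by a differential operator $\mathcal{B}_{ij}$ of order $2$. Up to a nonzero constant independent of $i,j$, its principal symbol at the covector $\tr(\zeta\,dx)$ is $(\zeta x\zeta)_{ij}$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:models}]
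Part (1) is immediate, and (2) follows from (1) and the moderate growth of the action of $\tG$ or $G$.

For $Y=X$, (3) follows by taking Schwartz functions on the sets of bases of the spaces $V$. For $Y=\tG$, choose $\varphi_0$ and a genuine $\eta\in C_c^\infty(\tG)$ with $\int\eta(h)\lambda(\iota(h)\varphi_0)\,dh=1$. Given $f\in\Sc(\tG)$, the function
\[
(x,h)\mapsto|\det x|^{(2n-1)/4}f(x)\eta(xh)
\]
is Schwartz on $G\times\tG$, and hence on $F^{n\times n}\times\tG$. Write it as $\int\xi(v,h)\psi(\tr xv)\,dv$. Then $\varphi=\int\xi(v,h)\mathbf{u}(v)\iota(h)\varphi_0\,dv\,dh$ depends continuously on $f$, and $K_\varphi=f$.

For $Y=X$, $wx_{ij}w^{-1}$ is a multiple of the invariant Laplacian $(\partial_{v_i},\partial_{v_j})$, and (4) is the chain rule. For $Y=\tG$, $x_{ij}=\kappa^{-1}E_{ji'}$ and $wx_{ij}w^{-1}=-\kappa^{-1}E_{j'i}$. On the functions $K_\varphi$, the unprimed $E_{li}$ acts by an operator of order $1$ with symbol $(\zeta x)_{il}$. The relation of Lemma~\ref{lemma:quadratic} for $C_{li}$ now expresses $\kappa^2\sum_jx_{jl}\mathcal{B}_{ij}$ as an operator with principal symbol $(\zeta x\zeta x)_{il}$. Since $x$ is invertible, (4) follows.
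\end{proof}

\section{The inversion formula}\label{section:inversion}
The measures on $N$ do not affect Theorem~\ref{theorem:main}. We take each coordinate measure to be self-dual for $\psi$ when $Y=\tG$, and for $\psi(2\,\cdot)$ when $Y=X$. For $x\in X$ let $r(x)$ be the number of negative eigenvalues of $x$ (zero if $F=\C$), and put
\[
\varepsilon(x)=(-1)^{r(x)(r(x)-1)/2}\,|\det x|^{(n-1)/2}\,\gamma(x).
\]
By Lemma~\ref{lemma:models}(2), the Kloosterman integrals of $K_\varphi$ and $\check K_\varphi$ converge.

\begin{theorem}\label{theorem:inversion}
Let $\phi\in\Pi_X$ and $\varphi\in\Pi_{\tG}$. If $K_\phi$ matches $K_\varphi$, then $\varepsilon\check K_{w\phi}$ matches $\check K_{w\varphi}$.
\end{theorem}
\begin{proof}[Proof of Theorem~\ref{theorem:inversion}]
We apply the reflections one at a time. For $0\leq k\leq n$ let
\[
N^{(k)}=\{\diag(u,\tp{u'}):u\in N_k,\ u'\in N_{n-k}\},\qquad\psi_k(\diag(u,\tp{u'}))=\psi(u)\psi(u')^{-1},
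\]
and for a function $K$ on $Y$ put
\[
\Omega_k(x,K)=\int K(\tp{u_1}\,x\,u_2)\psi_k(u_1)\psi_k(u_2),\qquad u_1,u_2\in N^{(k)}.
\]
For $z\in T$ and $1\leq k\leq n$ define $x_k^\pm(z)=\tp{\upsilon}\,z\,\upsilon$, where $\upsilon=1+z_{k\pm1}^{-1}E_{k\pm1,k}$. Here $\upsilon=1$ if $k\pm1$ is out of range, and in $\tG$ we replace $z$ by $\s(z)$. The matrix $x_k^\pm(z)$ is obtained from $z$ by putting $1$ in the positions $(k,k\pm1)$ and $(k\pm1,k)$, and adding $z_{k\pm1}^{-1}$ to $z_k$.

Let $\varphi_n$ be the given vector of $\Pi_Y$ and $\varphi_{k-1}=w_k\varphi_k$. Put
\[
A_k^Y(z)=\Omega_k(x_k^+(z),K_{\varphi_k}),\qquad B_k^Y(z)=\Omega_{k-1}(x_k^-(z),K_{\varphi_{k-1}}).
\]
In these integrals $u_1$ and $u_2$ are recovered from the two diagonal blocks by Gaussian elimination. So they converge absolutely and locally uniformly in $z$, by Lemma~\ref{lemma:models}(2).

\begin{claim}\label{claim:step}
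Fix $z$ and put $t=z_k$ and $\rho=|z_1\cdots z_{k-1}|/|z_{k+1}\cdots z_n|$. The function $s\mapsto A_k^Y(zd_k(s^2))$ extends to a Schwartz function, and
\[
B_k^Y(zd_k(s'^2))=c_Y\int_FA_k^Y(zd_k(s^2))\psi(2tss')\,ds,\qquad c_X=\rho^{1/2},\quad c_{\tG}=\gamma(t)\rho,
\]
where $ds$ is self-dual for this kernel.
\end{claim}

Let $k\geq2$ and assume $z'_k=z_k+z_{k-1}^{-1}\neq0$. Put $z'_{k-1}=z_{k-1}z_k/z'_k$, and $z'_i=z_i$ for the other indices. Then $x_k^-(z)=x^+_{k-1}(z')$ as matrices, and $z\mapsto z'$ is a bijection between dense open subsets of $T$.

\begin{claim}\label{claim:sign}
If $F=\R$, then $x_k^-(z)=\sgn(z_{k-1}z'_{k-1})\,x^+_{k-1}(z')$ in $\tG$.
\end{claim}

Both claims are proved below. Define
\[
\tau_k(z)=\prod_{i\leq k}|z_i|^{(k-i)/2}\gamma(z_i)^{n-i}\prod_{i>k}|z_i|^{(i-k-1)/2}\gamma(z_i)^{n-i-1}.
\]
Since $\tau_n=\tau$, the hypothesis reads $A_n^X=\tau_nA_n^{\tG}$. Assume $A_k^X=\tau_kA_k^{\tG}$. The function $\tau_k(zd_k(s^2))$ does not depend on $s$, and $\tau_{k-1}=\tau_k\gamma(z_k)^{-1}\rho^{-1/2}$. Hence Claim~\ref{claim:step} gives $B_k^X=\tau_{k-1}B_k^{\tG}$.

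Let $k\geq2$. The absolute value of $\tau_{k-1}$ does not involve $z_{k-1}$ or $z_k$. The binary forms $\langle z_{k-1},z_k\rangle$ and $\langle z'_{k-1},z'_k\rangle$ are isometric, so they have the same Weil index. Therefore
\[
\tau_{k-1}(z')/\tau_{k-1}(z)=\gamma(z'_{k-1})^2/\gamma(z_{k-1})^2.
\]
This is $1$ over $\C$, and over $\R$ it is the sign in Claim~\ref{claim:sign}. Thus $A_{k-1}^X=\tau_{k-1}A_{k-1}^{\tG}$ on a dense set, and by continuity on $T$.

After $n$ steps we obtain $\Omega_0(z,K_{w\phi})=\tau_0(z)\Omega_0(\s(z),K_{w\varphi})$. Inverting the argument of $K$ turns $\Omega(a,\check K)$ into $\Omega_0(a^{-1},K)$ on $X$, and into $\Omega_0(\s(a)^{-1},K)$ on $\tG$. The theorem follows, since
\[
\s(a)^{-1}=(-1)^{r(a)(r(a)-1)/2}\s(a^{-1}),\qquad\tau_0(a^{-1})=\tau(a)|\det a|^{(1-n)/2}\gamma(a)^{-1}.
\]

\begin{proof}[Proof of Claim~\ref{claim:step}]
Take $Y=\tG$. Let $M=N_{k-1}\times\{1\}\times\tp{N_{n-k}}$. For $m_1,m_2\in M$, the element $g=\tp{m_1}\s(z)m_2$ is $k$-split of type $(y,t)$. Here $y=\diag(y_<,y_>)$, and the subscripts refer to the indices less than $k$ and greater than $k$. Every element of $N^{(k)}$ is uniquely $m\,u_k(q_<)$ with $m\in M$, and every element of $N^{(k-1)}$ is uniquely $m\,u_k(q_>)$. The transpose of the last block of $m$ fixes $e_{k+1}$, and the transpose of its first block fixes $e_{k-1}$. Hence $A_k(zd_k(s^2))$ and $B_k(zd_k(s'^2))$ are the integrals over $m_1,m_2$, against $\psi_k(m_1m_2)$, of
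\begin{align}
\label{eq:inner A}&\int\Xi^g_{\varphi_k}(p,q,s)\psi(p_{k-1}+q_{k-1})\,dp_<\,dq_<,&&\tp{y_>}p_>=y_>q_>=e_{k+1},\\
\label{eq:inner B}&\int\Xi^g_{\varphi_{k-1}}(p',q',s')\psi(-p'_{k+1}-q'_{k+1})\,dp'_>\,dq'_>,&&\tp{y_<}p'_<=y_<q'_<=e_{k-1}.
\end{align}
By Theorem~\ref{theorem:Shalika},
\[
\Xi^g_{\varphi_{k-1}}(p',q',s')=\gamma(t)|\det y|\int\Xi^g_{\varphi_k}(p,q,s)\psi\bigl(\tp{p}yq'+\tp{p'}yq+2tss'\bigr)\,dp\,dq\,ds.
\]
Substitute this in \eqref{eq:inner B}. The prescribed values of $p'_<$ and $q'_<$ produce the character in \eqref{eq:inner A}. Fourier inversion in $p'_>$ and $q'_>$ imposes the condition in \eqref{eq:inner A}, with the factor $|\det y_>|^{-2}$. So \eqref{eq:inner B} is $\gamma(t)\rho$ times the Fourier transform in $s$ of \eqref{eq:inner A}. The norms of $m_1,m_2$ are polynomially bounded by $\|y\|$, so by Theorem~\ref{theorem:Shalika}(3) the integral over $m_1,m_2$ converges in $\Sc(F)$.

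For $Y=X$ put $m_1=m_2$, $p=q$ and $p'=q'$, and use Lemma~\ref{lemma:symmetric}. The factors $\gamma(t)|\det y|$ and $|\det y_>|^{-2}$ become $|\det y|^{1/2}$ and $|\det y_>|^{-1}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:sign}]
The generators $c_k$ and $c_{k-1}$ are adjacent in $\s(z)$, and the others commute with the unipotent elements involved. So we may assume $n=k=2$. The common matrix is $x=\left(\begin{smallmatrix}z_1&1\\1&z'_2\end{smallmatrix}\right)$. A lift of $x$ is determined by a lift of the orthogonal factor in its polar decomposition. The two lifts in question are obtained by continuation from $\s(z)$ and $\s(z')$, along paths of symmetric matrices.

If $x$ is definite, the orthogonal factor is constant along both paths, and $z,z'$ have the same signs. The lifts then agree.

If $x$ is indefinite, the lifts of its orthogonal factor are the $c_v$, where $v$ is a unit eigenvector with negative eigenvalue. They correspond to the two components of the cone $\tp{v}xv<0$. By continuity, $\tp{\upsilon}\s(z)\upsilon$ corresponds to the component of $\upsilon^{-1}e_i$, where $z_i<0$. The vectors $\upsilon^{-1}e_i$ are
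\[
v_1=(1,0),\quad v_2=(-1/z_1,1)\quad\text{for }z,\qquad v'_1=(1,-1/z'_2),\quad v'_2=(0,1)\quad\text{for }z'.
\]
Two vectors of the cone lie in the same component if and only if their product under $x$ is negative. We have
\[
\tp{v_1}xv'_1=z'_1,\qquad\tp{v_2}xv'_2=z_2,\qquad\tp{v_1}xv'_2=1,\qquad\tp{v_2}xv'_1=-z'_1/z_1.
\]
Thus if $z_i<0$ and $z'_j<0$, the lifts agree when $i=j$ and differ when $i\neq j$.
\end{proof}
\end{proof}

\section{Smooth transfer}\label{section:transfer}
Assume $n\geq2$. Let $W\subset Z$ be defined by the linear equations
\[
x_{ij}=0\quad(i+j\leq n),\qquad x_{1n}=x_{2,n-1}=\ldots=x_{n1},
\]
and let $W_z$ be the affine space of matrices in $W$ with $x_{1n}=z$. If $w_0$ is the antidiagonal permutation matrix, the elements of $W_z$ are $zw_0u$ with $u\in N$. When such a matrix is symmetric, it equals $\tp{(u^{1/2})}\,zw_0\,u^{1/2}$. So $W_z$ is a single $H$-orbit. Since $\det x=\pm z^n$ on $W_z$, only finitely many of these orbits lie in $Y^d$.

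Let $Y'$ be $Y$ or $Y^d$. View the underlying set of matrices as a real variety, and let $\mathcal{O}$ be its ring of complex-valued regular functions. Denote by $\mathcal{I}$ and $\mathcal{I}_W$ the ideals generated by the real and imaginary parts of the equations of $Z$ and $W$. Let $\mathfrak{h}$ be the complexified Lie algebra of $H$. For a space $\mathcal{E}$ of functions, write $\mathfrak{h}_\chi\mathcal{E}$ for the span of the functions $Af+d\chi(A)f$, with $A\in\mathfrak{h}$ and $f\in\mathcal{E}$. Their Kloosterman integrals vanish.

A complex point is called relevant if $d\chi$ vanishes on its stabilizer in $\mathfrak{h}$. The following lemma is a case of the familiar classification of relevant orbits.

\begin{lemma}\label{lemma:relevant}
$\mathcal{I}_W$ vanishes at every relevant complex zero of $\mathcal{I}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:relevant}]
A complex point is a complex matrix $x$, or a pair of them if $F=\C$, and we treat each one separately. Relevance means that $d\chi$ is the pullback of a covector $\tr(\zeta\,dx)$ under the orbit map, where $\zeta$ is symmetric if $Y=X$. After scaling $\zeta$, this says that $A=\zeta x$ and $B=\tp{(x\zeta)}$ have $1$'s on the subdiagonal and $0$'s below it. Hence the matrices
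\[
u_A=(e_1,Ae_1,\ldots,A^{n-1}e_1),\qquad u_B=(e_1,Be_1,\ldots,B^{n-1}e_1)
\]
are upper triangular unipotent, and they are equal if $Y=X$. Because $xA=\tp{B}x$, the matrix $\tp{u_B}xu_A$ is the Hankel matrix $(m_{i+j-2})$, where $m_l=\tp{e_1}xA^le_1$. If $m_0=\ldots=m_{i-2}=0$, then $\Delta_i=\pm m_{i-1}^i$. So $m_0=\ldots=m_{n-2}=0$, and this matrix satisfies the equations of $W$. These are preserved by $H$.
\end{proof}

\begin{lemma}\label{lemma:finite}
\begin{enumerate}
\item The space $\mathcal{I}\Sc(Y^d)+\mathfrak{h}_\chi\Sc(Y^d)$ has finite codimension in $\Sc(Y^d)$.
\item A distribution on $Y'$ which is supported on $Z$ and annihilates $\mathfrak{h}_\chi C_c^\infty(Y')$ is supported on $W$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:finite}]
Let $\mathcal{E}$ be $\Sc(Y^d)$, or $C_c^\infty(O)$ for an open set $O\subset Y'$. For an $H$-stable ideal $\mathfrak{a}$ put $\mathcal{E}[\mathfrak{a}]=\mathcal{E}/(\mathfrak{a}\mathcal{E}+\mathfrak{h}_\chi\mathcal{E})$.

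\begin{claim}\label{claim:devissage}
If $\mathfrak{a}$ contains a power of $\mathcal{I}$, then $\mathcal{E}[\mathfrak{a}]$ has a finite filtration whose graded pieces are quotients of $\mathcal{E}[\mathcal{I}_W]$.
\end{claim}

Granting this, take $\mathcal{E}=\Sc(Y^d)$. The equations of $W$ are transversal to $Y^d$, so $\mathcal{E}/\mathcal{I}_W\mathcal{E}=\Sc(W\cap Y^d)$ by Hadamard's lemma. For each of the finitely many orbits in $W\cap Y^d$, the coinvariants of its Schwartz space form a quotient of $\Sc(H)/\mathfrak{h}_\chi\Sc(H)\cong\C$. This proves (1).

For (2), take $O$ relatively compact and disjoint from $W$. Then $\mathcal{I}_W\mathcal{E}=\mathcal{E}$, so $\mathcal{E}[\mathcal{I}^r]=0$ for all $r$. The distribution has finite order on $O$, so it annihilates $\mathcal{I}^r\mathcal{E}$ for large $r$. Hence it vanishes on $O$.

\begin{proof}[Proof of Claim~\ref{claim:devissage}]
Let $\mathfrak{a}$ be a maximal counterexample. If $P\notin\mathfrak{a}$ is $H$-invariant modulo $\mathfrak{a}$, multiplication by $P$ gives an exact sequence
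\[
\mathcal{E}[(\mathfrak{a}:P)]\to\mathcal{E}[\mathfrak{a}]\to\mathcal{E}[\mathfrak{a}+(P)]\to0.
\]
By maximality $(\mathfrak{a}:P)=\mathfrak{a}$. An associated prime $\mathfrak{p}$ of $\mathfrak{a}$ is $H$-stable, since $H$ is connected. Since $H$ is unipotent, $(\mathfrak{a}:\mathfrak{p})/\mathfrak{a}$ contains a nonzero invariant $P$. Thus $\mathfrak{a}=\mathfrak{p}$ is prime. Let $\Sigma$ be its complex variety.

The ideal $\mathfrak{a}$ does not contain $\mathcal{I}_W$, because it is a counterexample. So by Lemma~\ref{lemma:relevant}, the generic point of $\Sigma$ is not relevant. Fix a basis $A_i$ of $\mathfrak{h}$. Let $\mathfrak{b}$ be the set of functions $P=\sum P_i\,d\chi(A_i)$, where $P_i\in\mathcal{O}$ and the vector field $\sum P_iA_i$ vanishes at every point of $\Sigma$. This is an $H$-stable ideal. Linear algebra over the function field of $\Sigma$ shows that it strictly contains $\mathfrak{a}$.

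For such $P_i$, the field $\sum P_iA_i$ maps $\mathcal{E}$ into $\mathfrak{a}\mathcal{E}$. Also $\sum A_i(P_i)\in\mathfrak{a}$. Indeed, on each orbit in $\Sigma$ this function is the divergence of the zero vector field, with respect to an invariant volume form. Therefore
\[
Pf\equiv\sum_i\bigl(A_i+d\chi(A_i)\bigr)(P_if)\pmod{\mathfrak{a}\mathcal{E}}.
\]
Thus $\mathcal{E}[\mathfrak{a}]=\mathcal{E}[\mathfrak{b}]$, contradicting maximality.
\end{proof}
\end{proof}

\begin{lemma}\label{lemma:transversal}
Let $D\neq0$ be a distribution supported on a closed submanifold. Let $\mathcal{B}$ be a differential operator whose principal symbol does not vanish identically on any conormal space of the submanifold. Then $D\circ\mathcal{B}\neq0$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lemma:transversal}]
Near a point of its support, $D$ is a polynomial in the normal derivatives, whose coefficients are distributions on the submanifold. Composition with $\mathcal{B}$ multiplies the top homogeneous part by the symbol, restricted to the conormal bundle. After a linear change of the normal coordinates, this symbol is locally a unit times a polynomial which is monic in one variable. Multiplication by it is therefore injective.
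\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We use induction on $n$, the case $n=1$ being trivial.

It is enough to prove the transfer on each $Y^d$. Indeed, take $d=\pm1$ if $F=\R$ and $d=1$ if $F=\C$. Scalar multiplication makes $\coprod_dF^\circ\times Y^d$ a finite covering of $Y$, and $\tau(ra)=|r|^{n(n-1)/4}\tau(a)$ for $r\in F^\circ$. So we may tensor the space of matching pairs with $\Sc(F^\circ)$, absorb the power of $|r|$, and sum over the fibers.

Fix $d$ and one of the two sides $Y$, and put $\Sc=\Sc(Y^d)$. Let $\mathcal{C}$ be the Fr\'echet space of matching pairs on $X^d$ and $\tG^d$, and let $\mathcal{M}\subset\Sc$ be its projection. We must show $\mathcal{M}=\Sc$. We know that $\mathcal{M}$ contains $\mathfrak{h}_\chi\Sc$, and by Lemma~\ref{lemma:descent} it contains $\Sc(Y^d\setminus Z)$.

\begin{claim}\label{claim:leading term}
$\Sc=\mathcal{M}+\mathcal{I}\Sc$.
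\end{claim}

The proof is given after the present argument. Let $\delta=(\delta_1,\ldots,\delta_l)$ be the real coordinates of $(\Delta_1,\ldots,\Delta_{n-1})$. They are constant on orbits, so multiplication by a polynomial or a test function in $\delta$ preserves $\mathcal{C}$. Let $f\in\Sc$. Iterating the claim, we find elements $c_\alpha\in\mathcal{C}$, indexed by multi-indices $\alpha$, whose projections $f_\alpha$ satisfy
\[
f-\sum_{|\alpha|<r}\delta^\alpha f_\alpha\in\mathcal{I}^r\Sc\qquad\text{for all }r.
\]
Take $\beta\in C_c^\infty(\R^l)$ equal to $1$ near $0$. A Schwartz seminorm of $\beta(\delta/\epsilon)\delta^\alpha c_\alpha$ which involves $r$ derivatives is $O(\epsilon^{|\alpha|-r})$. Hence for sufficiently small $\epsilon_\alpha$, the series $\sum_\alpha\beta(\delta/\epsilon_\alpha)\delta^\alpha c_\alpha$ converges in $\mathcal{C}$. Its projection differs from $f$ by a function which vanishes with all derivatives on $Z$. This function belongs to $\Sc(Y^d\setminus Z)\subset\mathcal{M}$, so $f\in\mathcal{M}$.

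\begin{proof}[Proof of Claim~\ref{claim:leading term}]
The space $\mathcal{M}+\mathcal{I}\Sc$ is a continuous image of a Fr\'echet space, and has finite codimension by Lemma~\ref{lemma:finite}(1). It is therefore closed. Suppose that it is annihilated by a tempered distribution $D\neq0$ on $Y^d$. By Lemma~\ref{lemma:finite}(2), $D$ is supported on $W\cap Y^d$. Define a continuous functional on $\Pi_Y$ by
\[
\ell(\varphi)=D(\varepsilon\check K_{w\varphi}|_{Y^d})=D'(K_{w\varphi}),
\]
where $\varepsilon$ is omitted if $Y=\tG$. The distribution $D'$ on $Y$ is nonzero. It is supported over finitely many of the affine spaces
\[
W'_z=\{x: x_{ij}=0\ (i+j>n+1),\ x_{i,n+1-i}=z\ (1\leq i\leq n)\}.
\]

Assume that $K_\varphi$ belongs to $\Sc(Y)$ and has a match. By Lemma~\ref{lemma:models}(3), the match also comes from a vector in the other model. Then Theorem~\ref{theorem:inversion} shows $\ell(\varphi)=0$. In particular $\ell(\varphi)=0$ if $K_\varphi=0$. So by Lemma~\ref{lemma:models}(3) there is a distribution $\widehat D$ on $Y$ such that $\ell(\varphi)=\widehat D(K_\varphi)$ whenever $K_\varphi\in\Sc(Y)$. It annihilates $\mathfrak{h}_\chi\Sc(Y)$, and by Lemma~\ref{lemma:descent} also $\Sc(Y\setminus Z)$. Hence it is supported on $W$.

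Let $P=P_0\cdot\det$, where $P_0=x_{1n}-x_{2,n-1}$, except that $P_0=x_{11}$ if $Y=X$ and $n=2$. Then $P$ vanishes on $W$ and on the singular matrices. The function $v\mapsto\ell(\mathbf{u}(v)\varphi)$ grows polynomially, with an exponent independent of $\varphi$. By Lemma~\ref{lemma:models}(1), its Fourier transform takes a test function $\xi$ supported in $\{P\neq0\}$ to $\widehat D(\xi K_\varphi)=0$. So this Fourier transform is supported on $\{P=0\}$ and has bounded order. It follows that for some $R$, $\ell(P^R\varphi)=0$ for all $\varphi$. By Lemma~\ref{lemma:models}(3) and (4), this means
\begin{equation}\label{eq:killed}
D'\circ P(\mathcal{B})^R=0,\qquad\mathcal{B}=(\mathcal{B}_{ij}).
\end{equation}

Let $x\in W'_z$, and let $\zeta$ be antidiagonal with nonzero entries $\zeta_{i,n+1-i}=t_i$. If $Y=X$ we require $t_i=t_{n+1-i}$. Then $\zeta$ is conormal to $W'_z$. The matrix $\zeta x\zeta$ is invertible, with antidiagonal entries $zt_i^2$. Outside the exceptional case we can choose $t_1^2\neq t_2^2$, and then $P(\zeta x\zeta)\neq0$. Now \eqref{eq:killed} contradicts Lemma~\ref{lemma:transversal}.

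Finally let $Y=X$ and $n=2$, and write $(a,b,c)=(x_{11},x_{12},x_{22})$. Since $D$ annihilates $\mathcal{I}\Sc$, it is an equivariant distribution on the submanifold $\{a=0\}$ of $X^d$. Hence $D'$ is a nonzero combination of measures $\psi(b_za)\,da$ on the lines $\{b=z,\ c=0\}$, with $b_z\neq0$. Up to a constant,
\[
\mathcal{B}_{11}=4(a\partial_a^2+\partial_a+b\partial_a\partial_b)+c\partial_b^2.
\]
On $c=0$, the part of $\mathcal{B}_{11}^R$ of highest order in $\partial_b$ is $(4b\partial_a)^R\partial_b^R$. As $zb_z\neq0$, we get $D'\circ\mathcal{B}_{11}^R\neq0$. This distribution is supported on the same lines, and the symbol of $\det\mathcal{B}$ does not vanish at the conormal vectors $\zeta$ above. So Lemma~\ref{lemma:transversal} contradicts \eqref{eq:killed} in this case too.
\end{proof}
\end{proof}

\begin{thebibliography}{AG13}
\bibitem[AG08]{AG08} A.~Aizenbud and D.~Gourevitch, \emph{Schwartz functions on Nash manifolds}, Int. Math. Res. Not. (2008).
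\bibitem[AG13]{AG13} A.~Aizenbud and D.~Gourevitch, \emph{Smooth transfer of Kloosterman integrals (the Archimedean case)}, Amer. J. Math. 135 (2013).
\bibitem[BM]{BM} E.~M.~Baruch and Z.~Mao, \emph{Bessel identities in the Waldspurger correspondence over the real numbers}, Israel J. Math. 145 (2005).
\bibitem[CQ]{CQ} J.~Chai and Z.~Qi, \emph{Bessel identities in the Waldspurger correspondence over the complex numbers}, Israel J. Math. 235 (2020).
\bibitem[Do1]{Do1} V.~C.~Do, \emph{Le lemme fondamental m\'etaplectique de Jacquet et Mao en \'egales caract\'eristiques}, arXiv:1207.3007.
\bibitem[Do2]{Do2} V.~C.~Do, \emph{Transfer to characteristic zero of Jacquet--Mao's metaplectic fundamental lemma} (2018); see also \emph{Transfer factors for Jacquet--Mao's metaplectic fundamental lemma}, arXiv:1511.01692.
\bibitem[GRS]{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, \emph{On a correspondence between cuspidal representations of $\GL_{2n}$ and $\widetilde{\mathrm{Sp}}_{2n}$}, J. Amer. Math. Soc. 12 (1999).
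\bibitem[J87]{J87} H.~Jacquet, \emph{On the nonvanishing of some $L$-functions}, Proc. Indian Acad. Sci. Math. Sci. 97 (1987).
\bibitem[J91]{J91} H.~Jacquet, \emph{Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[J03]{J03} H.~Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. 120 (2003).
\bibitem[Ka]{Ka} E.~Kaplan, \emph{The characterization of theta-distinguished representations of $\GL_n$}, arXiv:1502.06643.
\bibitem[KM]{KM} E.~Kaplan and J.~M\"ollers, \emph{A Godement--Jacquet type integral and the metaplectic Shalika model}, arXiv:1603.01671.
\bibitem[KP]{KP} D.~A.~Kazhdan and S.~J.~Patterson, \emph{Metaplectic forms}, Publ. Math. IH\'ES 59 (1984).
\bibitem[Lu]{Lu} A.~R.~Lucas, \emph{Small unitary representations of the double cover of $\SL(m)$}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[Mao]{Mao} Z.~Mao, \emph{A fundamental lemma for metaplectic correspondence}, J. Reine Angew. Math. 496 (1998).
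\bibitem[Of]{Of} O.~Offen, \emph{Kloosterman--Fourier inversion and symmetric matrices}, Bull. Soc. Math. France 133 (2005).
\bibitem[Sh]{Sh} J.~A.~Shalika, \emph{The multiplicity one theorem for $\GL_n$}, Ann. of Math. 100 (1974).
\bibitem[Tr]{Tr} F.~Tr\`eves, \emph{Topological vector spaces, distributions and kernels}, Academic Press, 1967.
\bibitem[Wa]{Wa} N.~Wallach, \emph{Real reductive groups II}, Academic Press, 1992.
\bibitem[We]{We} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).
\bibitem[Zou]{Zou} J.~Zou, \emph{Supercuspidal representations of $\GL_n(F)$ distinguished by an orthogonal involution}, arXiv:2011.07349.
\end{thebibliography}
\end{document}
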